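# Convex regularization is minimax optimal on every convex set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least squares over a convex set can miss the minimax rate by a power of the dimension. We prove that a convex penalty always repairs this. For every closed convex set there is one convex penalty whose penalized least squares estimator is minimax optimal, up to a universal constant, at every noise level. The proof has two parts. First, for any weighted family of linear models, a seminorm built by optimal transport satisfies the sharp model selection oracle inequality. In particular, a seminorm attains the best-subset prediction rate for every design matrix. Second, the minimax rate of a convex set is given by its global metric entropy once a suitable subspace is removed. Flows on trees show that the penalty cannot be replaced by a smaller convex constraint. The same flows disprove the "Geometric Lemma" conjecture of Milman and Szarek.

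## 1. Results

We observe $Y=\theta+\sigma Z$, where $Z$ is a standard Gaussian vector in $\mathbb R^n$. The minimax risk of a set $K$ is
$$R(K,\sigma)=\inf_{\hat\theta}\sup_{\theta\in K}\mathbb E|\hat\theta-\theta|^2 .$$
A *penalty* is a proper lower semicontinuous convex function $g:\mathbb R^n\to(-\infty,\infty]$. Its estimator is
$$\hat\theta_g=\arg\min_x\ \tfrac12|Y-x|^2+\sigma g(x).\tag{1}$$
This is a 1-Lipschitz function of $Y$. The least squares estimator (LSE) over $K$ is the case where $g$ is $0$ on $K$ and $+\infty$ elsewhere.

We write $B$ for the closed Euclidean unit ball, $B(x,r)=x+rB$, and $P_E$ for the orthogonal projection onto a subspace $E$. The least number of balls of radius $r$ that cover $A$ is $N(A,r)$. The letters $c,C$ denote positive universal constants.

### 1.1 Convex constraints

The LSE can be polynomially suboptimal [1, 2]. Chatterjee and Lafferty [3] found that this happens for flows on trees. They suggested studying penalization and convex relaxations, and posed the problem of closing the gap efficiently. Wang [4] recently determined the minimax rate on every tree and attained it with a polynomial-time exponentially weighted aggregate.

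For general convex sets, Neykov [5] characterized the minimax rate by local entropy and attained it with an estimator based on iterated packings. Prasadan and Neykov [6] characterized when the LSE is optimal. Efficient estimators that are optimal up to logarithmic factors are known for linear images of $\ell_1$ balls [1] and for symmetric norm balls [7]. To my knowledge, no optimality result for estimators of the form (1) was known for general convex sets.

**Theorem 1.** *Let $K\subset\mathbb R^n$ be nonempty, closed and convex.*

*(a) There is a penalty $g$ such that, for all $\sigma>0$,*
$$\sup_{\theta\in K}\mathbb E|\hat\theta_g-\theta|^2\le C\,R(K,\sigma).$$

*(b) There is a seminorm $\Omega$ such that, for all $t,\sigma>0$,*
$$\sup_{\theta\in tK}\mathbb E|\hat\theta_\Omega-\theta|^2\le C\,\bigl(R(tK,\sigma)+\sigma^2\bigr).$$

The estimator in (b) does not use $t$. For tree flows, it adapts to the unknown flow at the root.

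### 1.2 Model selection by a convex penalty

Oracle inequalities over arbitrary families of linear models are known for model selection [8], exponential weights [9] and Q-aggregation [10]. These estimators are not 1-Lipschitz in general, so they are not of the form (1).

In sparse regression, the Lasso and Slope attain the rate $s\log(ep/s)$ under restricted eigenvalue conditions [11]. The Lasso needs a condition of this kind [12], and there are designs on which a broad class of coordinate-separable penalties fails [13]. The next theorem shows that convexity itself is no obstacle. Put
$$\Delta_g(v)=\mathbb E\operatorname{dist}^2(Z,\partial g(v)).$$

**Theorem 2.** *Let $(V_m)$ be a finite or countable family of affine subspaces of $\mathbb R^n$, of dimensions $d_m$. Suppose $\sum_m e^{-L_m}\le1$, and set*
$$c_m=\bigl(\sqrt{2L_m}+\sqrt{3d_m}\bigr)^2+1 .$$
*There is a penalty $g$ with $\Delta_g(v)\le c_m$ for all $m$ and all $v\in V_m$. For all $\theta\in\mathbb R^n$ and $\sigma>0$ it satisfies*
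$$\mathbb E|\hat\theta_g-\theta|^2\le\inf_m\bigl\{\operatorname{dist}^2(\theta,V_m)+\sigma^2c_m\bigr\}.\tag{2}$$
*If the $V_m$ are linear subspaces that span $\mathbb R^n$, then $g$ can be taken to be a seminorm. If the $V_m$ are points, one can take $c_m=2L_m$.*

**Corollary 3.** *For every $n\times p$ matrix $X$ there is a seminorm $h$ on $\mathbb R^p$ with the following property. Let $\hat\beta$ minimize $\frac12|Y-Xb|^2+\sigma h(b)$. Then, for all $\theta$ and $\sigma$, all $1\le s\le p$, and all $s$-sparse $\beta$,*
$$\mathbb E|X\hat\beta-\theta|^2\le|X\beta-\theta|^2+\sigma^2s\Bigl(\sqrt{2\log(2ep/s)}+\sqrt3\Bigr)^2+\sigma^2 .$$

*Proof.* Work in the column space of $X$, since the component of $\theta$ orthogonal to it adds equally to both sides. Give the span of each set of $s$ columns the weight $L=s\log(2ep/s)$. Then $\sum e^{-L}\le\sum_{s\ge1}2^{-s}=1$. Take $h(b)=g(Xb)$, with $g$ from Theorem 2. ∎

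As $s/p\to0$, the remainder is $(2+o(1))\sigma^2s\log(p/s)$. This is the exact asymptotic minimax risk for $X=I$ [14, Ch. 8], so the leading constant cannot be improved.

The quantity $\Delta_g(v)$ also bounds the statistical dimension of the descent cone of $g$ at $v$ [15]. Hence minimizing the seminorm of Theorem 2 recovers any fixed $v\in V_m$, with high probability, from $O(c_m)$ noiseless Gaussian measurements [16].

### 1.3 A global entropy formula

The Yang–Barron formula [17] expresses minimax rates through global entropy. It holds only for sufficiently rich classes, and fails even for a long interval. For convex sets, removing one subspace corrects it.

**Theorem 4.** *For every nonempty closed convex $K$ and every $\sigma>0$, with universal constants,*
$$R(K,\sigma)\asymp\inf_{E,\ \varepsilon>0}\Bigl\{\varepsilon^2+\sigma^2\dim E+\sigma^2\log N(P_{E^\perp}K,\varepsilon)\Bigr\},$$
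*where $E$ ranges over linear subspaces.*

For tree flow polytopes, a formula of this kind is proved in [4].

### 1.4 Constraints cannot replace penalties

One might hope to repair the LSE by projecting onto a convex subset of $K$, such as the convex hull of a net. A conjecture of Milman and Szarek [18], restated in [19, §5] and called the *Geometric Lemma*, concerns exactly such hulls. It asserts that if $A$ is the convex hull of $2^k$ points and $N(A,1)\le2^k$, then
$$\mathbb E\sup_{x\in A\cap B}\langle Z,x\rangle\le C\sqrt k .$$
They proved this with an extra factor $(\log R)^3$ when $A\subset RB$.

The *flow polytope* of a rooted tree with edge weights $w_e$ is the convex hull of the vectors $(w_e\mathbf 1\{e\in\pi\})_e$ over root-to-leaf paths $\pi$. When the $w_e^2$ are integers, subdivide each edge $e$ into $w_e^2$ edges. This identifies the polytope isometrically with the flows of [3] that have root value 1 and no internal leaks.

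**Theorem 5.** *For arbitrarily large $k$ the following hold.*

*(a) There is a flow polytope $K$ with $R(K,1)\le Ck$ such that, at $\sigma=1$, the LSE over any nonempty closed convex $K'\subset K$ has worst-case risk at least $ck\log k$ on $K$.*

*(b) There is a flow polytope $A$ with at most $e^k$ vertices, $N(A,1)\le e^{10k}$, and*
$$\mathbb E\sup_{x\in A\cap B}\langle Z,x\rangle\ge c\sqrt k\,\log k .$$
*In particular, the Geometric Lemma conjecture is false.*

Section 6 shows that Theorem 1 fails for nonconvex $K$.

**Scope.** Theorems 1 and 2 are existence theorems. I do not claim that the penalties can be evaluated in polynomial time. The estimator uses $\sigma$ and may lie outside $K$. Projecting it onto $K$ can only reduce its loss.

### 1.5 Standard tools

Let $\gamma$ denote standard Gaussian measure. We use the following facts.

- If $S\subset\rho B$ is finite, then $\max_{s\in S}\langle Z,s\rangle$ has mean at most $\rho\sqrt{2\log|S|}$ and variance at most $\rho^2$. If $S$ contains $q$ points at mutual distances at least $\delta$, the mean is at least $c\delta\sqrt{\log q}$ (Sudakov).
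- Talagrand's inequality [20] states that $W_2^2(\nu,\gamma)\le2\,\mathrm{KL}(\nu\|\gamma)$. In $\mathbb R^d$ it implies
$$\mathbb E\operatorname{dist}^2(Z,A)\le2\log\frac1{\gamma(A)},\qquad \int|x|^2d\nu\le\Bigl(\sqrt d+\sqrt{2\,\mathrm{KL}(\nu\|\gamma)}\Bigr)^2.\tag{3}$$
- For convex $K$, Le Cam's two-point bound gives
$$R(K,\sigma)\ge c\min\{\operatorname{diam}(K)^2,\sigma^2\}.\tag{4}$$

## 2. Proof of Theorem 2

We begin with a standard inequality (compare [21]). For every penalty $g$ and every $v$,
$$|\hat\theta_g-\theta|^2\le|v-\theta|^2+\sigma^2\operatorname{dist}^2(Z,\partial g(v)).\tag{5}$$
To see this, write $\hat\theta=\hat\theta_g$ and take $u\in\partial g(v)$. Since $Y-\hat\theta\in\sigma\partial g(\hat\theta)$, monotonicity of $\partial g$ gives
$$|\hat\theta-\theta|^2+|\hat\theta-v|^2-|v-\theta|^2=2\langle\hat\theta-\theta,\hat\theta-v\rangle\le2\sigma\langle Z-u,\hat\theta-v\rangle\le\sigma^2|Z-u|^2+|\hat\theta-v|^2 .$$

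Thus (2) follows from the bound on $\Delta_g$. We prove that bound first on average over finitely many points, then at each of those points, and then everywhere.

### Step 1. An average bound from optimal transport

Fix distinct points $v_1,\dots,v_M$ and labels $m(i)$ with $v_i\in V_{m(i)}$. For $p\in\mathbb R^M$ define
$$C_i(p)=\{z:\langle z,v_i\rangle-p_i\ge\langle z,v_l\rangle-p_l\text{ for all }l\},\qquad r_i(p)=\mathbb E\operatorname{dist}^2(Z,C_i(p)).$$
Let $\mathcal P$ be the set of $p$ for which all the cells $C_i(p)$ are nonempty.

**Lemma 6.** *For every probability vector $\mu$ with positive entries, there is $p\in\mathcal P$ with $\sum_i\mu_ir_i(p)\le\sum_i\mu_ic_{m(i)}$.*

*Proof.* We choose $p$ with $\gamma(C_i(p))=\mu_i$ for all $i$. This is semi-discrete optimal transport [22]. To find $p$, minimize
$$\mathbb E\max_i(\langle Z,v_i\rangle-p_i)+\sum_i\mu_ip_i .$$
This function is unchanged when a constant is added to $p$, and it is at least $\sum_i\mu_ip_i$ when $\min_ip_i=0$. So it has a minimizer. Ties have probability zero, so its partial derivatives are $\mu_i-\gamma(C_i(p))$, and they vanish at the minimizer.

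Fix a label $m$ that occurs. Put
$$I=\{i:m(i)=m\},\qquad A=\bigcup_{i\in I}C_i(p),\qquad q_m=\gamma(A)=\sum_{i\in I}\mu_i,\qquad \ell_m=\log(1/q_m).$$
Let $V$ be the linear space parallel to $V_m$. Write $z=x+y$ with $x\in V$ and $y\in V^\perp$.

The key observation is that $\langle y,v_i\rangle$ is the same for all $i\in I$. So the index in $I$ that maximizes $\langle z,v_i\rangle-p_i$ depends only on $x$. Call it $i(x)$; it is unique for almost every $x$. For such $x$, the whole slice $A_x=\{y\in V^\perp:x+y\in A\}$ satisfies
$$x+A_x\subset C_{i(x)}(p).$$
Put $a(x)=\gamma_{V^\perp}(A_x)$. By (3), whenever $a(x)>0$,
$$r_{i(x)}(p)\le\mathbb E\operatorname{dist}^2(Z,x+A_x)\le d_m+|x|^2+2\log\frac1{a(x)} .\tag{6}$$

Let $\nu$ be the probability measure on $V$ with density $a/q_m$ relative to $\gamma_V$. Under $\nu$, the index $i(x)$ equals $i$ with probability $\mu_i/q_m$. Also
$$\kappa:=\mathrm{KL}(\nu\|\gamma_V)=\ell_m-\int\log\frac1a\,d\nu\le\ell_m .$$
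Integrate (6) against $\nu$ and use the second inequality in (3):
$$\sum_{i\in I}\frac{\mu_i}{q_m}r_i(p)\le d_m+\bigl(\sqrt{d_m}+\sqrt{2\kappa}\bigr)^2+2(\ell_m-\kappa)\le2d_m+2\sqrt{2d_m\ell_m}+2\ell_m .\tag{7}$$

It remains to replace $\ell_m$ by $L_m$. Put $\xi_m=\ell_m-L_m$. Since
$$2\sqrt{2d_m\ell_m}\le2\sqrt{2d_mL_m}+d_m+2(\xi_m)_+,$$
the right side of (7) is at most $c_m-1+2\xi_m+2(\xi_m)_+$. By Jensen's inequality, $\sum_mq_m\xi_m\le\log\sum_me^{-L_m}\le0$. Moreover,
$$\sum_mq_m(\xi_m)_+=\sum_me^{-L_m}e^{-\xi_m}(\xi_m)_+\le1/e .$$
Summing (7) with weights $q_m$ proves the lemma.

If all $d_m=0$, the right side of (7) is $2L_m+2\xi_m$, so $c_m=2L_m$ suffices. ∎

### Step 2. From the average to each point

The inequalities defining the cells are linear in $(z,p)$. Hence, for $\tau\in[0,1]$,
$$\tau C_i(p)+(1-\tau)C_i(p')\subset C_i(\tau p+(1-\tau)p').$$
So $\mathcal P$ is convex, and each $r_i$ is finite and convex on $\mathcal P$. It follows that
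$$U=\{y\in\mathbb R^M:\text{ for some }p\in\mathcal P,\ y_i>r_i(p)-c_{m(i)}\text{ for all }i\}$$
is nonempty, convex and upward closed.

Let $\eta>0$, and suppose $(\eta,\dots,\eta)\notin U$. A separating hyperplane gives a probability vector $\mu$ with $\sum_i\mu_i(r_i(p)-c_{m(i)})\ge\eta$ for all $p\in\mathcal P$. Since $r_i\ge0$, this sum stays positive on $\mathcal P$ when $\mu$ is mixed with a small amount of the uniform distribution. That contradicts Lemma 6. So some $p$ has $r_i(p)<c_{m(i)}+\eta$ for every $i$.

For this $p$, define the penalty
$$g(x)=\min\Bigl\{\sum_i\lambda_ip_i:\ \lambda\ge0,\ \sum_i\lambda_i=1,\ \sum_i\lambda_iv_i=x\Bigr\},$$
with $\min\emptyset=+\infty$. If $z\in C_i(p)$, then $g(x)\ge p_i+\langle z,x-v_i\rangle$ for all $x$. Since $p_i\ge g(v_i)$, we get $C_i(p)\subset\partial g(v_i)$. Therefore $\Delta_g(v_i)\le c_{m(i)}+\eta$ for every $i$.

### Step 3. Passing to the limit

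Choose a countable set $F\subset\bigcup_mV_m$ that contains a dense subset of each $V_m$. Label each $v\in F$ by a model $m(v)$ that contains it and has the smallest $c_m$. Such a model exists because only finitely many $c_m$ lie below any bound. Let $F_l\uparrow F$ be nonempty finite sets. Step 2 gives penalties $g_l$ with $\Delta_{g_l}(v)\le c_{m(v)}+1/l$ on $F_l$.

Let $T_l(y)=\arg\min_x\frac12|y-x|^2+g_l(x)$ be the proximal map of $g_l$. Then
$$u\in\partial g_l(v)\iff T_l(v+u)=v.\tag{8}$$
Moreau [23] proved that a map is the proximal map of a penalty if and only if it is 1-Lipschitz and is the gradient of a convex function.

Fix $v\in F_1$. The numbers $\Delta_{g_l}(v)$ are bounded, so there is a bounded sequence $u_l\in\partial g_l(v)$. By (8) and Arzelà–Ascoli, we may pass to a subsequence along which $T_l$ converges locally uniformly. The limit is again a 1-Lipschitz gradient of a convex function. So it is the proximal map of a penalty $g$.

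Let $v\in F$. By (8), every limit point of a sequence $u_l\in\partial g_l(v)$ lies in $\partial g(v)$. Thus, for every $z$,
$$\operatorname{dist}(z,\partial g(v))\le\liminf_l\operatorname{dist}(z,\partial g_l(v)).$$
Fatou's lemma gives $\Delta_g(v)\le c_m$ on $F\cap V_m$. The graph of $\partial g$ is closed, so the same argument extends this bound to all of $V_m$.

### Step 4. A seminorm

Suppose the $V_m$ are linear and span $\mathbb R^n$. Let $h$ be the support function of the closed convex hull of $\bigcup_x\partial g(x)$.

Let $v\in V_m$, and let $u$ be a limit point of vectors $u_l\in\partial g(lv)$ as $l\to\infty$. For any $x$ and $w\in\partial g(x)$, monotonicity gives $\langle u_l-w,lv-x\rangle\ge0$. Dividing by $l$ and passing to the limit gives $\langle u,v\rangle\ge\langle w,v\rangle$. Hence $u\in\partial h(v)$. Since $lv\in V_m$, Fatou's lemma gives $\Delta_h(v)\le c_m$.

Put $\Omega(x)=\frac12(h(x)+h(-x))$. This function is even, sublinear and finite on every $V_m$, so it is a seminorm on $\mathbb R^n$. Finally, $\partial\Omega(v)\supset\frac12(\partial h(v)-\partial h(-v))$. By convexity and the symmetry of $Z$,
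$$\Delta_\Omega(v)\le\tfrac12\bigl(\Delta_h(v)+\Delta_h(-v)\bigr)\le c_m .$$
This proves Theorem 2. ∎

## 3. Convex sets of small local entropy

A set is *$r$-separated* if its distinct points are at distance strictly greater than $r$. Let $M(A,r)$ be the largest size of an $r$-separated subset of $A$. Then $M(A,2r)\le N(A,r)\le M(A,r)$. If $A$ is closed and convex, covering centers can be taken in $A$, by projecting them onto $A$.

Call a closed convex set $A$ **$(k,r)$-thin** if
$$M(A\cap B(x,r),\,r/4)\le e^k\qquad\text{for all }x\in A.$$
Closed convex subsets inherit this property. Shrinking toward $x$ shows that a $(k,r)$-thin set is $(k,r')$-thin for all $r'\ge r$. Refining a cover $j$ times therefore gives
$$N(A,\delta)\le e^{jk}N(A,4^j\delta)\qquad(\delta\ge r).\tag{9}$$

**Proposition 7.** *If $K$ is $(k,r)$-thin, there is a subspace $E$ with $\dim E\le Ck$ and $N(P_{E^\perp}K,Cr)\le e^{Ck}$.*

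Inequality (9) alone costs $k$ at every scale up to the diameter. We will remove subspaces so that these costs decrease geometrically.

### 3.1 Thinness survives differences and contractions

The next proof combines Ruzsa's covering argument from additive combinatorics with a product-of-packings argument used in [19].

**Lemma 8.** *Let $A$ be compact and $(k,r)$-thin, and let $Q$ be linear with $\|Q\|\le1$. Then $Q(A-A)$ is $(10k,256r)$-thin. If $0\in A$, so is its subset $QA$.*

*Proof.* Put $\epsilon=1/256$ and $D=A-A$. Let $T\subset A$ be maximal such that $t-t'\notin\epsilon D+4rB$ for distinct $t,t'\in T$. Let $U\subset A$ be a maximal $1024r$-separated set.

The $|T||U|$ points $t+\epsilon u$ are $4r$-separated and lie in $(1+\epsilon)A$. By (9),
$$|T||U|\le M(A,2r)\le N(A,r)\le e^{5k}N(A,1024r)\le e^{5k}|U| .$$
So $|T|\le e^{5k}$. By maximality, $A\subset T+\epsilon D+4rB$. Taking differences and applying $Q$, we find that $D'=QD$ satisfies
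$$D'\subset T'+2\epsilon D'+8rB\qquad\text{for some }T'\text{ with }|T'|\le e^{10k}.\tag{10}$$

Put $\rho=256r$. Let $S\subset D'\cap B(x,\rho)$ be $\rho/4$-separated, and let $W\subset D'$ be a maximal $3\rho$-separated set. The $|S||W|$ points $(s+w)/2$ lie in $D'$ and are $\rho/8$-separated. On the other hand, (10) and $D'\subset W+3\rho B$ give
$$D'\subset T'+2\epsilon W+14rB .$$
Since $14r\le\rho/16$, we obtain $|S||W|\le|T'||W|$. Hence $|S|\le e^{10k}$. ∎

### 3.2 Halving the local entropy

**Lemma 9.** *There is a universal positive integer $b$ with the following property. If $D=-D$ is compact and $(k,r)$-thin, then there is a subspace $E$ with $\dim E\le4^bk$ such that $P_{E^\perp}D$ is $(k/2,4^br)$-thin.*

*Proof.* If $k<\log2$, then $D$ is $(0,r)$-thin and we take $E=\{0\}$. So assume $k\ge\log2$. Let $j$ be a large universal integer, fixed at the end. Set
$$\alpha=4^{-j},\qquad\delta=256r,\qquad\rho=\alpha^{-9/2}\delta,\qquad d=\lceil8k\alpha^{-4}\rceil .$$
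If $n\le d$, take $E=\mathbb R^n$. Otherwise consider the compact convex set of symmetric matrices
$$\mathcal Q=\{Q:\ 0\preceq Q\preceq I,\ \operatorname{tr}(I-Q)\le d\}.$$

**Claim.** *For some $Q\in\mathcal Q$, the set $QD$ is $(k/20,\rho)$-thin.*

The claim implies the lemma. Let $E$ be spanned by the eigenvectors of $Q$ with eigenvalue below $1/2$. Then $\dim E\le2d$. Let $Q'$ equal $(2Q)^{-1}$ on $E^\perp$ and $0$ on $E$. Then $\|Q'\|\le1$ and $P_{E^\perp}D=Q'(QD-QD)$. By Lemma 8, this set is $(k/2,256\rho)$-thin.

Suppose the claim is false. Put $q=\lfloor e^{k/20}\rfloor+1$ and $\ell=\log q$, so that
$$\max\{\log2,\ k/20\}\le\ell\le2k .$$

*Step 1: a continuous family of packings.* For each $Q\in\mathcal Q$, some ball of radius $\rho$ centered in $QD$ contains $q$ points of $QD$ that are $\rho/4$-separated. Subtract the center and divide by two. Since $D$ is symmetric and convex, this gives $x_1,\dots,x_q\in D$ with
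$$|Qx_i|<\rho,\qquad|Qx_i-Qx_l|>\rho/8\quad(i\ne l).$$
These conditions are open in $Q$. So finitely many tuples $(x_i^a)_{i\le q}$, each valid on a relatively open set $O_a$, serve all of $\mathcal Q$. Let $(\varphi_a)$ be a continuous partition of unity subordinate to $(O_a)$.

For $Q\in O_a$, let $S_a=\{\pm Qx^a_i:i\le q\}$, and let $s_a(z)$ maximize $\langle z,\cdot\rangle$ over $S_a$. The maximizer is unique for almost every $z$, and it is an odd function of $z$. Define
$$A_a(Q)=\mathbb E\bigl[s_a(Z)Z^{\mathsf T}\bigr].$$
This matrix is the Hessian at $0$ of the smooth convex function $x\mapsto\mathbb E\max_{s\in S_a}\langle x+Z,s\rangle$. So it is symmetric and positive semidefinite. Its range lies in the range of $Q$. It is continuous in $Q$ by dominated convergence. The bounds on Gaussian maxima give, for a universal $c_0>0$,
$$c_0\rho\sqrt\ell\le\operatorname{tr}A_a(Q)\le2\rho\sqrt\ell,\qquad\Bigl\|\max_{s\in S_a}\langle Z,s\rangle\Bigr\|_{L^2}\le3\rho\sqrt\ell .\tag{11}$$
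Put $A(Q)=\sum_a\varphi_a(Q)A_a(Q)$.

*Step 2: a choice of $Q$ for which $A(Q)$ has no large eigenvalue.* Let $\Pi$ be the projection onto $\mathcal Q$ in Hilbert–Schmidt norm. By Brouwer's theorem, the map $Q\mapsto\Pi(Q-A(Q))$ has a fixed point. Fix such a $Q$ from now on, and write $A=A(Q)$. Then $\operatorname{tr}(AQ)\le\operatorname{tr}(A\tilde Q)$ for all $\tilde Q\in\mathcal Q$.

Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $A$, with orthonormal eigenvectors $f_i$. Put $\tau_i=\langle(I-Q)f_i,f_i\rangle\in[0,1]$, so that $\sum_i\tau_i\le d$. Take $I-\tilde Q$ to be the projection onto the span of $f_1,\dots,f_d$. This gives
$$\sum_{i\le d}\lambda_i\le\sum_i\lambda_i\tau_i\le d\lambda_d+\sum_{i\le d}(\lambda_i-\lambda_d)\tau_i .$$
If $\lambda_1>\lambda_d$, this forces $\tau_1=1$, that is, $Qf_1=0$. That is impossible, because $f_1$ then lies in the range of $A$, and hence in the range of $Q$. So $\lambda_1=\lambda_d\le\operatorname{tr}A/d$. By (11),
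$$\|A\|_{HS}^2\le(\operatorname{tr}A)^2/d\le\alpha^4\rho^2.\tag{12}$$

*Step 3: a short vector that is well correlated with the noise.* We use Maurey's averaging method with correlated samples. Put $t=\alpha^{-6}$. Let $Z,Z_1,\dots,Z_t$ be standard Gaussian vectors, and let $a_1,\dots,a_t$ have law $(\varphi_a(Q))_a$, all independent. Define
$$G_i=\alpha Z+\sqrt{1-\alpha^2}\,Z_i,\qquad X=\frac1t\sum_{i=1}^ts_{a_i}(G_i)\in QD .$$
Since $\mathbb E[Z\mid G_i]=\alpha G_i$,
$$\mathbb E\langle Z,X\rangle=\alpha\operatorname{tr}A\ge c_0\alpha\rho\sqrt\ell .\tag{13}$$

The function $\bar s=\sum_a\varphi_a(Q)s_a$ is odd and bounded by $\rho$. Its Hermite component of degree one is $z\mapsto Az$. The conditional mean $\mathbb E[X\mid Z]$ is obtained from $\bar s$ by the Ornstein–Uhlenbeck operator, which multiplies the component of degree $m$ by $\alpha^m$. The even components vanish, so
$$\mathbb E\bigl|\mathbb E[X\mid Z]\bigr|^2\le\alpha^2\|A\|_{HS}^2+\alpha^6\rho^2 .$$
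Given $Z$, the summands of $X$ are independent, so $\mathbb E|X-\mathbb E[X\mid Z]|^2\le\rho^2/t$. With (12), this gives
$$\mathbb E|X|^2\le3\alpha^6\rho^2 .$$

*Step 4: contradiction.* Put $u=\alpha^{3/2}\rho$. Note that $u=4^{3j}\delta=\delta\sqrt t$. By Markov's inequality, $\mathbb P(|X|>u)\le3\alpha^3$. Also $\langle Z,X\rangle\le t^{-1}\sum_i\max_{s\in S_{a_i}}\langle Z,s\rangle$. So (11) and Cauchy–Schwarz give
$$\mathbb E\bigl[\langle Z,X\rangle\mathbf 1_{|X|>u}\bigr]\le6u\sqrt\ell .$$

Given $a_1,\dots,a_t$, the vector $X\mathbf 1_{|X|\le u}$ lies in a fixed subset of $QD\cap uB$ with at most $(2q)^t+1\le e^{3t\ell}$ points. By Lemma 8, $QD$ is $(10k,\delta)$-thin. By (9), the set $QD\cap uB$ contains a $\delta$-net of itself with at most $e^{30jk}\le e^{600j\ell}$ points. Write each possible value of $X\mathbf 1_{|X|\le u}$ as a net point plus a remainder of norm at most $\delta$. The bound on Gaussian maxima gives
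$$\mathbb E\bigl[\langle Z,X\rangle\mathbf 1_{|X|\le u}\bigr]\le u\sqrt{1200j\ell}+\delta\sqrt{6t\ell}\le38\sqrt j\,u\sqrt\ell .$$

Adding the two bounds and comparing with (13) yields $c_0\le44\sqrt j\,2^{-j}$. This is false for a large universal $j$. The claim follows, and with it the lemma. ∎

### 3.3 Proof of Proposition 7

First let $K$ be compact. Put $D_0=K-K$, $k_i=10k\,2^{-i}$ and $r_i=256\cdot4^{bi}r$. By Lemma 8, $D_0$ is $(k_0,r_0)$-thin. Lemma 9 gives, inductively, subspaces $E_i$ with $\dim E_i\le4^bk_i$ such that $D_{i+1}=P_{E_i^\perp}D_i$ is $(k_{i+1},r_{i+1})$-thin.

Stop at the first index $I$ with $k_I<\log2$. Then $D_I\subset r_IB$, since otherwise $D_I\cap r_IB$ would contain two points at distance $r_I$.

Let $E=E_0+\dots+E_{I-1}$ and $P=P_{E^\perp}$. Then $\dim E\le20\cdot4^bk$. Since $PP_{E_i^\perp}=P$ for $i<I$, the set $D'=PD_0$ equals $PD_i$ for every $i\le I$. By Lemma 8, $D'$ is $(10k_i,256r_i)$-thin for every $i\le I$. So (9) gives
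$$N(D',256r_i)\le e^{10bk_i}N(D',256r_{i+1})\qquad(i<I).$$
Also $N(D',256r_I)=1$. Multiplying, we get $N(D',256r_0)\le e^{200bk}$. A translate of $PK$ lies in $D'$, which proves the compact case.

For unbounded $K$, fix $x_0\in K$ and apply the compact case to $K\cap B(x_0,l)$. Along a subsequence, the resulting projections $P_l$ converge to an orthogonal projection $P$ whose kernel has dimension at most $Ck$. A finite subset of $K$ that is $2Cr$-separated after applying $P$ is also $2Cr$-separated after applying $P_l$, for large $l$. Hence $N(PK,2Cr)\le M(PK,2Cr)\le e^{Ck}$. ∎

## 4. Proofs of Theorems 4 and 1

We use the bound $c_m\le4L_m+6d_m+1$.

**Proof of Theorem 4.** *Upper bound on the risk.* Fix $E$ and $\varepsilon$ with $N=N(P_{E^\perp}K,\varepsilon)$ finite. Then $K$ lies within distance $\varepsilon$ of a union of $N$ translates of $E$. Theorem 2 with $L_m=\log N$ gives
$$R(K,\sigma)\le\varepsilon^2+\sigma^2(4\log N+6\dim E+1).$$
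The final $1$ is absorbed by the other terms unless $N=1$ and $E=\{0\}$. In that case a constant estimator has risk at most $\varepsilon^2$.

*Lower bound on the risk.* Write $R=R(K,\sigma)$, which is at most $n\sigma^2$. If $\operatorname{diam}K\le\sigma$, take $E=\{0\}$, let $\varepsilon\downarrow\operatorname{diam}K$, and use (4).

Otherwise (4) gives $R\ge c\sigma^2$. Put $r^2=128R$. Suppose $K\cap B(x,r)$ contains $M\ge2$ points that are $r/4$-separated. Fano's inequality gives
$$R\ge\frac{r^2}{64}\Bigl(1-\frac{r^2/(2\sigma^2)+\log2}{\log M}\Bigr).$$
Hence $\log M\le128R/\sigma^2+2\le CR/\sigma^2$. So $K$ is $(CR/\sigma^2,r)$-thin. Proposition 7 supplies $E$ and $\varepsilon$ for which all three terms are at most $CR$. ∎

**Proof of Theorem 1(b).** For each integer $j\ge0$, let $\varepsilon_j$ be the infimum of the $\varepsilon\ge0$ for which some subspace $E$ satisfies
$$\dim E\le2^j,\qquad M(P_{E^\perp}K,\varepsilon)\le e^{2^j}.$$
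Discard the indices with $\varepsilon_j=\infty$. For the others, the infimum is attained, by the limiting argument at the end of §3.3. Thus
$$K\subset E_j+T_j+\varepsilon_jB,\qquad\dim E_j\le2^j,\qquad|T_j|\le e^{2^j}.$$
When $2^j\ge n$, take $E_j=\mathbb R^n$.

Apply Theorem 2 to the linear spaces $\operatorname{span}(E_j\cup\{x\})$, for all $j$ and all $x\in T_j$, with weights $L=2^{j+1}$. These weights are admissible because $\sum_{j\ge0}e^{-2^j}<1$. We obtain a seminorm $\Omega$, depending only on $K$, with $\Delta_\Omega\le21\cdot2^j$ on the spaces of index $j$.

Fix $t,\sigma>0$. Theorem 4, applied to $tK$, gives $E$ and $\varepsilon$ with
$$\varepsilon^2+\sigma^2H\le C\bigl(R(tK,\sigma)+\sigma^2\bigr),\qquad H=\dim E+\log N(P_{E^\perp}(tK),\varepsilon).$$
Let $j\ge0$ be least with $2^j\ge H$. Then $2^j\le2H+1$ and $t\varepsilon_j\le2\varepsilon$. Our spaces are linear, so each $\theta\in tK$ is within $t\varepsilon_j$ of a point $v$ in a space of index $j$. Therefore
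$$|v-\theta|^2+\sigma^2\Delta_\Omega(v)\le C\bigl(R(tK,\sigma)+\sigma^2\bigr).\tag{14}$$
Now apply (5). ∎

**Proof of Theorem 1(a).** If $K$ is unbounded, then $R(K,\sigma)\ge c\sigma^2$ by (4), and $g=\Omega$ works.

Otherwise let $a=\operatorname{diam}K$ and fix $x_0\in K$. Let $g$ equal $\Omega$ on $B(x_0,2a)$ and $+\infty$ elsewhere. The loss on $K$ is always at most $9a^2$. By (4), this settles the case $\sigma\ge a$.

If $\sigma<a$, the right side of (14) with $t=1$ is at most $CR(K,\sigma)$. Take $v$ as in (14). If $|v-\theta|\le a$, then $v\in B(x_0,2a)$, so $\partial g(v)\supset\partial\Omega(v)$ and (5) applies. If $|v-\theta|>a$, the loss is at most $9|v-\theta|^2\le CR(K,\sigma)$. ∎

## 5. Flows on trees: proof of Theorem 5

Let $J$ be a large integer, and put $k=16^J$ and $k_j=4^j$. Build a tree with its root at level $J$ and its leaves at level $2J$. For $J<j\le2J$, each vertex at level $j-1$ has $2^{k_j}$ children, joined to it by edges of weight
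$$w_j=k/\sqrt{k_j}.$$
Write $j(e)$ for the level of an edge $e$. There are at most $2^{4k_j/3}\le e^{k_j}$ edges at level $j$.

Let $S$ be the set of path vectors and $K_1=\operatorname{conv}S$. Then $|S|\le e^k$, and $|s|\le k$ for all $s\in S$. This scaling is the critical case for summation operators on trees studied by Lifshits and Linde [24]. The covering bound below uses their idea of separating heavy from light parts of the tree.

### The covering bound

A point of $K_1$ has coordinates $w_{j(e)}x_e$, where $x_e$ is the probability that a random root-to-leaf path uses $e$. Put $y_e=kx_e/k_{j(e)}$. Along any path, $y_e$ decreases by a factor of at least 4 at each step. So the sum of $\min(y_e,1/y_e)$ along a path is at most $8/3$. Averaging over the random path gives
$$\sum_e\min\bigl(w_{j(e)}^2x_e^2,\ k_{j(e)}\bigr)=k\sum_ex_e\min(y_e,1/y_e)\le3k.\tag{15}$$

Call $e$ *heavy* if $w_{j(e)}^2x_e^2>k_{j(e)}$. Round the heavy coordinates up to integers, and set the others to zero. By (15), the squared error is at most $3k$. The resulting vector $z$ has entries in $\{0,\dots,k\}$ and satisfies $\sum_{e:z_e\ne0}k_{j(e)}\le3k$. The number of such vectors is at most
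$$e^{9k}\prod_e\bigl(1+ke^{-3k_{j(e)}}\bigr)\le\exp\Bigl(9k+k\sum_je^{-2k_j}\Bigr)\le e^{10k}.$$
Hence
$$N(K_1,2\sqrt k)\le e^{10k}.\tag{16}$$

### Proof of (b)

Divide the children of the root into $k=2^{4J}$ equal groups. Each group has at least $2^{k_{J+1}/2}$ members. Within each group, build a path greedily, always taking the available edge with the largest $Z_e$.

This gives edge-disjoint paths with vectors $s_1,\dots,s_k\in S$. The noise at each new level is independent of the earlier choices. So, for a universal $c_1\in(0,1]$,
$$\mathbb E\langle Z,s_i\rangle\ge c_1\sum_jw_j\sqrt{k_j}=c_1Jk .$$
The $s_i$ are orthogonal, so their average $\bar x\in K_1$ satisfies
$$|\bar x|\le\sqrt k,\qquad\mathbb E\langle Z,\bar x\rangle\ge c_1Jk .\tag{17}$$
Since $J=\log_{16}k$, (16) and (17) prove (b) with $A=K_1/(2\sqrt k)$. ∎

### Proof of (a)

Attach one more leaf to the root, by an edge of weight $\rho$ with $\rho^2=\lfloor c_1Jk/3\rfloor$. Let $\theta_0$ be its path vector and $Z_0$ the noise on this edge. The new flow polytope is
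$$K=\{\theta_0+\eta(y-\theta_0):\ \eta\in[0,1],\ y\in K_1\}.$$
Discretize $\eta$ in steps of $1/k$ and use (16). This gives $N(K,4\sqrt k)\le(k+1)e^{10k}$. By Theorem 4, $R(K,1)\le Ck$.

Suppose the LSE over $K'\subset K$ has worst-case risk $r^2$ on $K$. For $s\in S$, let $s'\in K'$ be the mean of this estimator when $\theta=s$. Then $|s'-s|\le r$. Let $\bar x'\in K'$ be the average of $s_1',\dots,s_k'$. Apply (17), and the bound on Gaussian maxima to the at most $e^k$ vectors $s-s'$:
$$\mathbb E\langle Z,\bar x'\rangle\ge c_1Jk-r\sqrt{2k},\qquad|\bar x'-\theta_0|^2\le3(k+r^2+\rho^2).$$

Now take $\theta=\theta_0$, and let $\hat\theta$ be the LSE over $K'$. Since $|Y-\hat\theta|\le|Y-\bar x'|$,
$$\mathbb E\langle Z,\hat\theta-\theta_0\rangle\ge\mathbb E\langle Z,\bar x'-\theta_0\rangle-\tfrac12\mathbb E|\bar x'-\theta_0|^2\ge\tfrac12c_1Jk-3k-3r^2 .$$

For an upper bound, write $\hat\theta-\theta_0=\eta(y-\theta_0)$ with $y\in K_1$. Since $y\perp\theta_0$, we have $0\le\eta\le|\hat\theta-\theta_0|/\rho$. Also
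$$\langle Z,y-\theta_0\rangle\le\rho|Z_0|+\sum_jw_j\max_{e:\,j(e)=j}|Z_e| ,$$
and the right side has $L^2$ norm at most $CJk$. By Cauchy–Schwarz,
$$\mathbb E\langle Z,\hat\theta-\theta_0\rangle\le CJk\,r/\rho\le Cr\sqrt{Jk}.$$
For large $J$, the two bounds force $r^2\ge cJk$. ∎

## 6. Convexity of the parameter set is needed

**Proposition 10.** *Let $\sigma=1$, $\rho=8n$ and $\Theta=\{\rho e_1,\dots,\rho e_n\}$, with $n$ large. Then $R(\Theta,1)\le1$. Yet every 1-Lipschitz estimator, including every $\hat\theta_g$, has worst-case risk at least $c\log n$ on $\Theta$.*

*Proof.* Selecting the largest coordinate of $Y$ has risk at most $2\rho^2ne^{-\rho^2/4}\le1$.

Let $T$ be 1-Lipschitz, with risk at most $r^2$ on $\Theta$. By Markov's inequality, the set
$$G_i=\{z:\ |z|\le2\sqrt n,\ |T(\rho e_i+z)-\rho e_i|\le2r\}$$
has Gaussian measure at least $1/2$. Take $i\ne j$, $z\in G_i$ and $z'\in G_j$. Squaring the Lipschitz inequality at $\rho e_i+z$ and $\rho e_j+z'$ gives
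$$(z_j-z_i)+(z'_i-z'_j)\le4\sqrt2\,r+\frac{|z-z'|^2}{2\rho}\le6r+1 .$$
Put $p_{ij}=\sup_{z\in G_i}(z_j-z_i)$. Then $p_{ij}+p_{ji}\le6r+1$. So some $i$ has $p_{ij}\le3r+1$ for at least $(n-1)/2$ indices $j\ne i$. With probability at least $1/2$, the maximum of $Z_j-Z_i$ over these indices is at most $3r+1$. This forces $r\ge c\sqrt{\log n}$. ∎
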